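\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{cite}
\usepackage{hyperref}
\usepackage[margin=1.4in]{geometry}

\title{Monodromy and rigidity of aspherical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Harm}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Theorem}
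\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\begin{abstract}
We show that a smooth projective family of aspherical surfaces of general type is isotrivial if and only if it has finite monodromy in the outer automorphism group of the fundamental group. In particular, every such surface with finite $\Out(\pi_1)$ is rigid and defined over a number field. There are no assumptions on curvature or on the structure of the fundamental group.
\end{abstract}

\maketitle

\section*{Introduction}

A family of curves of genus at least two over a quasi-projective base can only vary if its monodromy is infinite. The same holds for abelian varieties, see Grothendieck \cite{Gro66} and Deligne \cite{Del71}. In both cases the fibers are aspherical and the monodromy takes values in the outer automorphism group of their fundamental group.

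In higher dimensions this group is often finite, and many aspherical manifolds are known to be rigid. Calabi--Vesentini \cite{CV60} proved infinitesimal rigidity for compact quotients of irreducible bounded symmetric domains of dimension at least two. Strong rigidity was established by Yau \cite{Yau77} for two-dimensional ball quotients, by Siu \cite{Siu80} for strongly negative curvature, by Jost--Yau \cite{JY85} for irreducible quotients of the bidisc and by Zheng \cite{Zhe95} for nonpositively curved K\"ahler surfaces of general type with $c_1^2>2c_2$. Yau conjectured that a negatively curved compact K\"ahler manifold of dimension at least two has only one complex structure, see Chen--Yang \cite{CY18}.

For aspherical surfaces which do have moduli, Jost--Yau \cite{JY83} determined the deformations of Kodaira fibrations and Catanese \cite{Cat00} those of surfaces isogenous to a product. These results are part of a general program to recover the moduli of aspherical projective manifolds from the fundamental group, which is surveyed in \cite{Cat15,Cat17}.

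All of these theorems use either curvature or a fibration over a curve. This raises the question whether asphericity alone forces every variation of the complex structure to be visible in $\Out(\pi_1)$. Our main theorem gives a positive answer for surfaces of general type.

\begin{maintheorem}\label{Isotriviality}
Let $f\colon X\to B$ be a smooth projective morphism onto a smooth connected quasi-projective variety and suppose that a fiber $M$ is an aspherical surface of general type. Then all fibers of $f$ are isomorphic if and only if the monodromy $\pi_1(B)\to\Out(\pi_1(M))$ has finite image.
\end{maintheorem}

A compact complex manifold is called rigid if all of its small deformations are biholomorphic to it. Applying Theorem \ref{Isotriviality} to the Hilbert scheme, we obtain

\begin{maintheorem}\label{Rigidity}
Let $M$ be an aspherical surface of general type such that $\Out(\pi_1(M))$ is finite.
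\begin{enumerate}
\item $M$ is rigid.
\item $M$ is defined over a number field.
\item Up to isomorphism, there are only finitely many aspherical surfaces of general type with fundamental group $\pi_1(M)$.
\end{enumerate}
\end{maintheorem}

The group $\pi_1(M)$ is not required to be hyperbolic, linear or residually finite. On the other hand, Theorem \ref{Rigidity} does not assert that $H^1(M,T_M)=0$ or that the complex structure is unique, and our proof is specific to surfaces, see Remark \ref{DimensionRemark}. Thus it does not prove Yau's conjecture.

The base in Theorem \ref{Isotriviality} need not be complete. This is essential for Theorem \ref{Rigidity} and it means that we have to deal with degenerate fibers. The following splitting theorem allows arbitrary degenerations.

\begin{maintheorem}\label{Splitting}
Let $Y$ be a smooth projective threefold and let $f\colon Y\to C$ be a surjective morphism with connected fibers onto a smooth curve. Suppose that a smooth fiber $M$ is an aspherical surface of general type. If $\pi_1(M)\to\pi_1(Y)$ has a left inverse, then $Y$ is birational over $C$ to $M\times C$.
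\end{maintheorem}

Example \ref{PencilExample} shows that asphericity cannot be weakened to the condition that the universal cover be Stein.

We now outline the proofs. Set $\Gamma=\pi_1(M)$. If the monodromy is trivial, then $\Gamma$ is a retract of $\pi_1(X)$. In Theorem \ref{RetractionExtends} we extend the retraction over the degenerate fibers. Nielsen fixed point theory, applied to A'Campo's model of the monodromy \cite{AC75}, shows that the components which obstruct the extension have total Euler characteristic zero. By the logarithmic Bogomolov--Miyaoka--Yau inequality they are then contracted in the canonical model. This reduces Theorem \ref{Isotriviality} to Theorem \ref{Splitting}.

In the situation of Theorem \ref{Splitting}, the retraction is induced by a map $u\colon Y\to M$. In Theorem \ref{FormsExtend} we prove that $u^*$ sends $L^2$ holomorphic $2$-forms on the universal cover of $M$ to classes of holomorphic forms $s$ on the $\Gamma$-cover of $Y$. This is an $L^2$ version of Deligne's theorem of the fixed part \cite{Del71}. As a consequence, the purely topological class $\alpha=u^*[\mathrm{pt}]\in H^4(Y)$ has the positive representatives
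\begin{align*}
\Psi_s=\sum_{g\in\Gamma}g^*(s\wedge\bar s).
\end{align*}

The main step is to compare two estimates for volumes of divisor classes $y$ with $y\cdot\alpha$ small. Since $\alpha$ is the square of a divisor class, the Hodge index theorem produces classes whose volume is at least linear in $y\cdot\alpha$. If two of the forms $s$ are linearly independent at some point, then Boucksom's degenerate Calabi--Yau theorem \cite{Bou02} shows that the volume is at most quadratic in $y\cdot\alpha$. Hence all forms $s$ are pointwise proportional, see Theorem \ref{RankOne}. They define a foliation with compact leaves, which trivializes the family. This last argument follows the $L^2$ Castelnuovo--de Franchis theorem for $1$-forms of Gromov \cite{Gro89} and Arapura--Bressler--Ramachandran \cite{ABR92}. The use of $L^2$ canonical forms together with Shafarevich maps goes back to Gromov \cite{Gro91}, Koll\'ar \cite{Kol93} and Campana \cite{Cam94}.

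\section{Preliminaries}

Throughout, $M$ is a smooth aspherical projective surface of general type, $\Gamma=\pi_1(M)$, and $e$ denotes the topological Euler characteristic. There are no rational curves on $M$, so $K_M$ is ample. Moreover, $0<K_M^2\leq 3e(M)$, and $\chi(\mathcal{O}_M)>0$ by Noether's formula. The group $\Gamma$ is infinite and torsion free. Since $e(M)\neq0$, its center is trivial \cite{Got65}. Every homomorphism $\pi_1(N)\to\Gamma$ is induced by a map $N\to M$, which is unique up to homotopy.

If $D$ is a proper closed analytic subset of a connected complex manifold $N$, then $\pi_1(N\setminus D)\to\pi_1(N)$ is onto and its kernel is normally generated by the meridians of the codimension one components of $D$.

For a finite complex $N$ with a map to $M$, let $\widetilde N$ be the induced $\Gamma$-cover and let $\bar H^k(\widetilde N)$ and $\bar H_k(\widetilde N)$ be its reduced $L^2$-cohomology and homology. These groups are homotopy invariant, they satisfy the K\"unneth formula and Poincar\'e--Lefschetz duality, and the sequence of a pair is weakly exact, i.e., each kernel is the closure of the preceding image. If $N$ is a closed Riemannian manifold, then $\bar H^k(\widetilde N)$ is isomorphic to the space $\Harm^k(\widetilde N)$ of $L^2$ harmonic forms. We refer to \cite[Chapter 1]{Lue02} for these facts.

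By elliptic estimates, the $C^m$-norms of an $L^2$ harmonic form on the translates of a compact set are square summable. In particular, such forms can be pulled back by smooth equivariant maps. If $N$ is K\"ahler, then the harmonic projection preserves types and commutes with the Lefschetz operators, and $\Harm^{p,0}(\widetilde N)$ consists of closed holomorphic forms.

\begin{lemma}\label{FormsExist}
We have $\bar H^0(\widetilde M)=\bar H^1(\widetilde M)=0$ and $\Harm^{2,0}(\widetilde M)\neq0$.
\end{lemma}
\begin{proof}
The first group vanishes because $\Gamma$ is infinite. By \cite{Gro89,ABR92}, a K\"ahler group with nonzero first $L^2$-Betti number is commensurable to a surface group. This is impossible for $\Gamma$, which has real cohomological dimension four. Atiyah's $L^2$-index theorem \cite{Ati76} now gives $\dim_\Gamma\Harm^{2,0}(\widetilde M)=\chi(\mathcal{O}_M)>0$.
\end{proof}

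We will use the following properties of the volume of $\Q$-divisors on a smooth projective threefold $Y$.
\begin{itemize}
\item[(V1)] The volume does not decrease under birational pushforward. If $N,N'$ are nef, then $\vol(N)=N^3$ and $\vol(N-N')\geq N^3-3N^2\cdot N'$, see \cite[Section 2.2]{Laz04}.
\item[(V2)] Let $x$ be big. For sufficiently divisible $m$ let $\mu_m\colon Y_m\to Y$ resolve the base locus of $|mx|$ and write $\mu_m^*x=N_m+E_m$, where $mN_m$ is the free part and $mE_m$ is the fixed part. Then $N_m^3\to\vol(x)$ and $N_m^2\cdot E_m\to0$. These are Fujita's approximation theorem \cite[Section 11.4]{Laz04} and the orthogonality estimate \cite[Theorem 4.1]{BDPP13}. The latter is stated for ample $N_m$ and extends to the nef and big case by Kodaira's lemma.
\item[(V3)] Let $\omega$ be a K\"ahler form with $\int_Y\omega^3=1$. Every big class $y$ contains a closed positive current whose absolutely continuous part $\tau$ satisfies $\tau^3=\vol(y)\,\omega^3$ almost everywhere \cite[Theorem 1.2]{Bou02}.
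\end{itemize}

\section{The meridians of a degenerate fiber}

Let $f\colon X\to B$ be a smooth projective family with fiber $M$ over an affine curve or a punctured disc and suppose that $\pi_1(B)\to\Out(\Gamma)$ is trivial. Since $\Gamma$ has trivial center, $\pi_1(X)$ is the direct product of $\Gamma$ and its centralizer. We denote by
\begin{align*}
\rho\colon\pi_1(X)=\Gamma\times\pi_1(B)\to\Gamma
\end{align*}
the projection. It is compatible with base change. In this section we show that $\rho$ extends to a compactification of $X$.

\begin{lemma}\label{NielsenLemma}
Let $W\to\Delta$ be a proper holomorphic map from a complex threefold onto a disc, which over the punctured disc is a family as above. Suppose that the central fiber $\sum_jm_jE_j$ has simple normal crossings. Let $\gamma_j$ be a meridian of $E_j$ and set $E_j^\circ=E_j\setminus\bigcup_{i\neq j}E_i$. Then
\begin{align*}
\sum_{j\,:\,\rho(\gamma_j)\neq1}m_j\,e(E_j^\circ)=0.
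\end{align*}
\end{lemma}
\begin{proof}
Let $Q\to S^1$ be the restriction of the family to a circle around the origin. We use A'Campo's model for $Q$ from \cite{AC75}. Consider a point of the central fiber which lies on exactly the components $E_j$ with $j\in J$. Over this point, $Q$ consists of the pairs $(\lambda,\theta)$, where $\lambda$ belongs to the standard simplex with vertex set $J$ and $\theta=(\theta_j)_{j\in J}$ is a tuple of normal directions to the $E_j$. The flow which at time $t$ rotates each $\theta_j$ by the angle $2\pi t\lambda_j/m_j$ covers the rotation of $S^1$. Its time one map is the monodromy $T\colon M\to M$.

Let $k$ be a common multiple of the $m_j$. A point is fixed by $T^k$ if and only if $k\lambda_j/m_j\in\Z$ for all $j$. Hence the fixed point set is a finite union of level sets of $\lambda$. Each of them is a deformation retract of an invariant neighborhood without further fixed points, so its index equals its Euler characteristic. If $\lambda$ is not a vertex, then the level set is fibered by tori of positive dimension and its index vanishes. If $\lambda$ is the vertex $j$, then the level set is homotopy equivalent to an $m_j$-sheeted cover of $E_j^\circ$. In this case the index is $m_je(E_j^\circ)$ and the closed orbit of length $k$ through each of its points is freely homotopic to $\gamma_j^{k/m_j}$.

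For every free homotopy class of loops in the mapping torus, the sum of the indices of the fixed points whose orbits lie in this class is a homotopy invariant of the map, see \cite[Section 1]{Jia96}. Since the outer monodromy is trivial and $M$ is aspherical, $T^k$ is homotopic to the identity. For the identity, $\rho$ is trivial on all closed orbits. Therefore the indices of the fixed points of $T^k$ whose orbits have nontrivial image under $\rho$ add up to zero. As $\Gamma$ is torsion free, $\rho(\gamma_j)^{k/m_j}\neq1$ is equivalent to $\rho(\gamma_j)\neq1$.
\end{proof}

Now let $B$ be an affine curve with smooth compactification $C$. After a finite base change, $f$ has a semistable model over $C$ by \cite{KKMS73}. According to Kawamata \cite[Theorems 4.1, 4.4 and 5.7]{Kaw94}, there is then a projective model $\X\to C$ of $X\to B$ with terminal singularities and relatively nef canonical divisor which has the following properties. The fibers of $\X$ are reduced and their components are normal. Furthermore, if $t$ is a local coordinate on $C$, then every point of a fiber is of one of the following types:
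\begin{enumerate}
\item $\{z_1z_2z_3=t\}$,
\item $\{z_1z_2=t\}/\Z_r$, where $r\geq1$ and $\Z_r$ acts on $(z_1,z_2,z_3)$ with weights $(a,-a,1)$ and $\gcd(a,r)=1$,
\item a point on a single component of the fiber, at which this component is smooth or has a quotient singularity.
\end{enumerate}
For a component $S$ of a fiber let $D_S$ be its intersection with the other components, let $S^\circ=S\setminus D_S$ and let $\gamma_S$ be a meridian. The pair $(S,D_S)$ is log canonical and $K_\X|_S=K_S+D_S$. By the base point free theorem \cite[Theorem 3.24]{KM98}, $K_\X$ is relatively semiample. It defines a birational morphism $\X\to\X^c$ onto the relative canonical model, which is an isomorphism over $B$.

\begin{proposition}\label{BadComponentsContracted}
Let $S$ be a component of a fiber over $C\setminus B$. If $\rho(\gamma_S)\neq1$, then $S$ is contracted by $\X\to\X^c$.
\end{proposition}
\begin{proof}
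We work over a small disc around a point of $C\setminus B$. Let $\Sigma$ be the finite set of points of type (b) with $r>1$ and of points of type (c) at which the fiber is singular. Choose a log resolution $W\to\X$ which is an isomorphism outside $\Sigma$ and toric over the points of type (b). We compute the contributions of the exceptional divisors to the sum in Lemma \ref{NielsenLemma}.

Over a point of type (b), the only toric divisor which is not contained in the central fiber is the strict transform of $\{z_3=0\}$. Hence every fixed point of the torus lies on at least two components of the central fiber. Thus, for each exceptional divisor, $E_j^\circ$ is a union of orbits of positive dimension and $e(E_j^\circ)=0$.

Let $p\in\Sigma\cap S^\circ$ be of type (c) and let $F_p$ be its Milnor fiber. By A'Campo's formula \cite{AC75}, the exceptional divisors over $p$ satisfy $\sum m_je(E_j^\circ)=e(F_p)$. Note that $F_p$ is a Stein surface bounded by the link of a quotient singularity. Hence it has the homotopy type of a $2$-complex and $\pi_1(F_p)$ is a quotient of the finite fundamental group of the link. This shows that $e(F_p)=1+b_2(F_p)\geq1$.

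Moreover, if $U$ is a Milnor neighborhood of $p$, then $\pi_1(U\setminus S)$ is an extension of $\Z$ by the finite group $\pi_1(F_p)$. Its image in the torsion free group $\Gamma\times\Z$ is therefore generated by the image of $\gamma_S$. It follows that $\rho(\gamma_j)$ is conjugate to $\rho(\gamma_S)^{m_j}$ for every divisor $E_j$ over $p$. In particular, $\rho(\gamma_j)\neq1$ if and only if $\rho(\gamma_S)\neq1$.

Consequently, Lemma \ref{NielsenLemma} yields
\begin{align}\label{EulerSum}
0=\sum_{S\,:\,\rho(\gamma_S)\neq1}\Big(e(S^\circ\setminus\Sigma)+\sum_{p\in\Sigma\cap S^\circ}e(F_p)\Big)\geq\sum_{S\,:\,\rho(\gamma_S)\neq1}e(S^\circ).
\end{align}

On the other hand, $(S,D_S)$ is log canonical and $K_S+D_S$ is semiample. The logarithmic Bogomolov--Miyaoka--Yau inequality, in the form given by Langer \cite[Theorem 0.1]{Lan03}, states that $(K_S+D_S)^2\leq3e_{\mathrm{orb}}(S,D_S)$. In the orbifold Euler number $e_{\mathrm{orb}}(S,D_S)$, the points of $D_S$ have weight zero and a quotient singularity in $S^\circ$ has weight one over the order of its local fundamental group. Thus
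\begin{align*}
0\leq(K_S+D_S)^2\leq3e(S^\circ).
\end{align*}
Together with \eqref{EulerSum} this shows $(K_\X|_S)^2=0$ whenever $\rho(\gamma_S)\neq1$, and the claim follows.
\end{proof}

\begin{theorem}\label{RetractionExtends}
Let $X\to B$ be a smooth projective family over an affine curve with fiber $M$ and trivial outer monodromy. After a finite base change, there is a smooth projective compactification $Y\to C$ such that $\pi_1(M)\to\pi_1(Y)$ has a left inverse.
\end{theorem}
\begin{proof}
By Proposition \ref{BadComponentsContracted}, $\rho$ is trivial on the meridians of all prime divisors in $\X^c\setminus X$. Hence $\rho$ factors through the fundamental group of the smooth locus $\X^c_{\mathrm{reg}}$.

Let $Y\to\X^c$ be a resolution which is an isomorphism over $\X^c_{\mathrm{reg}}$. The meridian of an exceptional divisor is represented by loops in $\X^c_{\mathrm{reg}}$ which are arbitrarily close to a singular point. The singularities of $\X^c$ are canonical, and Braun \cite{Bra21} proved that the smooth locus of a small neighborhood of a log terminal singularity has finite fundamental group. As $\Gamma$ is torsion free, $\rho$ is trivial on these meridians as well. Thus $\rho$ factors through $\pi_1(Y)$.
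\end{proof}

\section{Extension of holomorphic forms}

From now on let $f\colon Y\to C$ be as in Theorem \ref{Splitting}. Fix a K\"ahler form $\omega$ on $Y$ with $\int_Y\omega^3=1$. Let $\rho\colon\pi_1(Y)\to\Gamma$ be a left inverse of $\pi_1(M)\to\pi_1(Y)$ and let $u\colon Y\to M$ be a smooth map which induces $\rho$. Then $u|_M$ is homotopic to the identity and $\widetilde Y$ is connected.

Let $B\subset C$ be an affine open set over which $f$ is smooth and which contains $f(M)$. Set $X=f^{-1}(B)$ and $D=Y\setminus X$. Since $u$ restricts to a homotopy equivalence of degree one on every fiber over $B$, the map
\begin{align}\label{ProductMap}
(u,f)\colon X\to M\times B
\end{align}
is a proper map of degree one and a homotopy equivalence.

We write $F\in H^2(Y)$ for the class of a fiber and $\alpha\in H^4(Y)$ for the pullback under $u$ of the positive generator of $H^4(M,\Z)$. Note that $F\cdot\alpha=1$.

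\begin{lemma}\label{KernelOfRestriction}
The kernel $\mathcal{K}$ of the restriction $\bar H^2(\widetilde Y)\to\bar H^2(\widetilde M)$ is the closed linear span of the Poincar\'e duals of the compact irreducible components of $\widetilde D$. In particular, all of its elements have type $(1,1)$.
\end{lemma}
\begin{proof}
Let $U$ be the preimage under $f$ of a union of small closed discs around the points of $C\setminus B$ and let $X_0$ be the closure of $Y\setminus U$. Then $U\simeq D$ and $X_0\simeq M\times B$. By the K\"unneth formula and Lemma \ref{FormsExist}, the restriction $\bar H^2(\widetilde X_0)\to\bar H^2(\widetilde M)$ is an isomorphism. Weak exactness shows that $\mathcal{K}$ is the closure of the image of
\begin{align*}
\bar H^2(\widetilde Y,\widetilde X_0)\cong\bar H^2(\widetilde U,\partial\widetilde U)\cong\bar H_4(\widetilde U)\cong\bar H_4(\widetilde D).
\end{align*}
As $\widetilde D$ has real dimension four, the last group consists of the square summable $4$-cycles. A $4$-cycle has constant multiplicity along each irreducible component of $\widetilde D$. If it is square summable, then this multiplicity vanishes on the noncompact components.
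\end{proof}

\begin{theorem}\label{FormsExtend}
For every $\sigma\in\Harm^{2,0}(\widetilde M)$, the harmonic representative of the class $u^*[\sigma]\in\bar H^2(\widetilde Y)$ is a holomorphic $2$-form.
\end{theorem}
\begin{proof}
Let $\phi$ be the harmonic representative, let $s$ be its $(2,0)$-part and set $\kappa=\phi-s$. The restriction of $\phi$ to $\widetilde M$ represents $[\sigma]$. Its three components restrict to closed $L^2$ forms of pure type, and harmonic projection preserves types. Hence $s$ restricts to $[\sigma]$ and $\kappa\in\mathcal{K}$. By Lemma \ref{KernelOfRestriction}, $\kappa$ has type $(1,1)$.

The trace of $\kappa$ with respect to $\omega$ is an $L^2$ harmonic function on $\widetilde Y$, so it vanishes. Thus $\kappa$ is primitive and
\begin{align}\label{HodgeRiemann}
\int_{\widetilde Y}\phi\wedge\bar\kappa\wedge\omega=\int_{\widetilde Y}\kappa\wedge\bar\kappa\wedge\omega=-\|\kappa\|^2.
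\end{align}

On the other hand, $\widetilde M$ is contractible and therefore $\sigma$ is exact as a smooth form. Stokes' theorem gives $\int_Gu^*\sigma\wedge\omega=0$ for every compact component $G$ of $\widetilde D$. According to Lemma \ref{KernelOfRestriction}, the continuous functional $\int_{\widetilde Y}\phi\wedge(\,\cdot\,)\wedge\omega$ hence vanishes on $\mathcal{K}$. As $\bar\kappa\in\mathcal{K}$, equation \eqref{HodgeRiemann} implies $\kappa=0$.
\end{proof}

Let $\V$ be the space of holomorphic forms $s$ obtained in Theorem \ref{FormsExtend}. Restriction to $\widetilde M$ identifies $\V$ with $\Harm^{2,0}(\widetilde M)$. In particular, $\V$ is a nonzero Hilbert space with a unitary action of $\Gamma$. We use the norm $\|s\|^2=\int_{\widetilde M}\sigma\wedge\bar\sigma$.

\begin{corollary}\label{PositiveRepresentative}
For $s\in\V$, the series $\Psi_s=\sum_{g\in\Gamma}g^*(s\wedge\bar s)$ defines a smooth closed positive $(2,2)$-form on $Y$ with $[\Psi_s]=\|s\|^2\alpha$.

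In particular, $\alpha$ has type $(2,2)$. If $\mu\colon Y'\to Y$ is a birational morphism from a smooth projective threefold, then $\mu^*\alpha$ is nonnegative on effective and on nef divisors.
\end{corollary}
\begin{proof}
The series converges together with all derivatives. Let $\eta$ be a closed $2$-form on $Y$. Since $\widetilde Y$ is complete, the pairing $\int_{\widetilde Y}\eta\wedge a\wedge\bar b$ of closed $L^2$ forms $a,b$ only depends on their reduced cohomology classes. Thus
\begin{align*}
\int_Y\eta\wedge\Psi_s=\int_{\widetilde Y}\eta\wedge s\wedge\bar s=\int_{\widetilde Y}\eta\wedge u^*(\sigma\wedge\bar\sigma)=\int_Y\eta\wedge u^*\nu,
\end{align*}
where $\nu=\sum_gg^*(\sigma\wedge\bar\sigma)$ is a $4$-form on $M$ with integral $\|s\|^2$. The claims follow from Poincar\'e duality and Lemma \ref{FormsExist}.
\end{proof}

The next step is to write $\alpha$ as the square of a divisor class. Fix an ample class $A$ on $Y$ and set
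\begin{align*}
h=A|_M,\quad d=h^2>0,\quad\xi=u^*h.
\end{align*}
By construction, $\xi^2=d\alpha$ and $\xi\cdot\alpha=0$.

\begin{proposition}\label{PullbackIsAlgebraic}
The class $\xi$ lies in $\NS(Y)_\Q$. For every sufficiently large integer $b$, the class $\xi+bF$ is represented by the sum of an ample $\Q$-divisor and an effective $\Q$-divisor supported on $D$.
\end{proposition}
\begin{proof}
(a) Consider $\Phi=(u,f)\colon Y\to M\times C$. Pushforward commutes with restriction to $M\times B$, and there it is inverse to pullback by \eqref{ProductMap}. Hence $a-\Phi^*\Phi_*a$ vanishes on $X$ for every $a\in H^*(Y,\Q)$. The restriction to $X$ is injective on $H^1(Y)$, and its kernel on $H^2(Y)$ is spanned by the components of $D$. It follows that
\begin{align*}
H^1(Y)=u^*H^1(M)\oplus f^*H^1(C)\quad\text{and}\quad A=\xi+\Phi^*\beta+V,
\end{align*}
where $\beta\in H^1(M,\Q)\otimes H^1(C,\Q)$ and $V$ is a $\Q$-divisor supported on $D$.

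(b) We claim that $u^*$ preserves types on $H^1$. If $\theta\in H^{1,0}(M)$, then the $(0,1)$-part of $u^*\theta$ restricts to zero on $M$. By (a) it equals $f^*\bar\eta$ for some $\eta\in H^{1,0}(C)$. Since $u^*\theta\cup\alpha=0$ and $\alpha$ has type $(2,2)$, we obtain
\begin{align*}
0=\int_Yu^*\theta\cup f^*\eta\cup\alpha=\int_Yf^*(\bar\eta\wedge\eta)\cup\alpha=\int_C\bar\eta\wedge\eta
\end{align*}
and hence $\eta=0$.

(c) Let $\theta\in H^{1,0}(M)$ and $\eta\in H^{1,0}(C)$. By (b), the class $u^*\bar\theta\cup f^*\bar\eta$ has type $(0,2)$. Therefore
\begin{align*}
0=\int_Y(A-V)^2\cup u^*\bar\theta\cup f^*\bar\eta=\int_{M\times C}(h+\beta)^2\cup\bar\theta\cup\bar\eta=2\int_{M\times C}h\cup\beta\cup\bar\theta\cup\bar\eta.
\end{align*}
Only the $(2,0)$-part of $\beta$ contributes to the last integral, and the Hodge--Riemann relations on $M$ and $C$ show that this part vanishes. Thus $\beta$ has type $(1,1)$, and so does $\Phi^*\beta$ by (b). In particular, $\Phi^*\beta$ and $\xi=A-\Phi^*\beta-V$ lie in $\NS(Y)_\Q$.

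(d) The class $\Phi^*\beta$ vanishes on every curve in a fiber of $f$. Hence $A-\Phi^*\beta$ is relatively ample and becomes ample after adding a large multiple of $F$. Similarly, $-V$ becomes effective after adding a large multiple of the fibers in $D$.
\end{proof}

\section{Two volume estimates}

The class $\xi$ is ample on the fibers over $B$, but we do not know a priori that it is nef on $D$. The following proposition produces substitutes for the classes $\xi+tF$ which have the expected volume.

\begin{proposition}\label{LowerVolumeBound}
There is a constant $c_0>0$ with the following property. For every rational $0<t\leq1$ and every $\varepsilon>0$ there exists $y\in\NS(Y)_\Q$ such that
\begin{align*}
y\cdot\alpha=t,\quad y\cdot\omega^2\leq c_0,\quad\vol(y)\geq3dt-\varepsilon.
\end{align*}
\end{proposition}
\begin{proof}
Fix $b>0$ as in Proposition \ref{PullbackIsAlgebraic} and let $x$ be the $\Q$-divisor representing $\xi+bF$ which is given there. Then $x$ is big, the base locus of $|mx|$ lies in $D$ for sufficiently divisible $m$, and $x\cdot\alpha=b$.

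By (V2) there is a birational morphism $\mu\colon Y'\to Y$ and a decomposition $\mu^*x=N+E$, with $N$ nef and big and $E$ effective and supported over $D$, such that
\begin{align}\label{Orthogonality}
2N^2\cdot E+\frac{(N^2\cdot E)^2}{N^3}\leq\varepsilon.
\end{align}
We omit $\mu^*$ from the notation and set $c=N\cdot\alpha$. Corollary \ref{PositiveRepresentative}, applied to $N$ and to $E$, shows that
\begin{align*}
0\leq c\leq b.
\end{align*}
As $E$ is disjoint from the fibers over $B$, we have $N^2\cdot F=N\cdot\xi\cdot F=d$.

Since $N$ is nef, the Hodge index theorem gives $(N\cdot E^2)\,N^3\leq(N^2\cdot E)^2$. Together with \eqref{Orthogonality} this implies
\begin{align*}
N\cdot x^2=N^3+2N^2\cdot E+N\cdot E^2\leq N^3+\varepsilon.
\end{align*}
On the other hand, $\xi^2=d\alpha$ and $F^2=0$ yield
\begin{align*}
N\cdot x^2=N\cdot\xi^2+2b\,N\cdot\xi\cdot F=d(c+2b)\geq3dc.
\end{align*}
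Hence $N^3\geq3dc-\varepsilon$.

Set $y=\mu_*(N+(t-c)F)$. Then $y\cdot\alpha=t$. Regardless of the sign of $t-c$, property (V1) shows that
\begin{align*}
\vol(y)\geq N^3+3(t-c)\,N^2\cdot F\geq3dt-\varepsilon.
\end{align*}
Finally, $y=x-\mu_*E+(t-c)F$ and hence $y\cdot\omega^2\leq(x+F)\cdot\omega^2=:c_0$.
\end{proof}

\begin{lemma}\label{UpperVolumeBound}
Suppose that $s_1,s_2\in\V$ are linearly independent at some point of $\widetilde Y$. Then there is $c_1>0$ such that every big class $y\in\NS(Y)_\Q$ satisfies
\begin{align*}
\vol(y)\leq c_1\,(y\cdot\alpha)^2\,(y\cdot\omega^2).
\end{align*}
\end{lemma}
\begin{proof}
Set $\Psi=\Psi_{s_1}+\Psi_{s_2}$. Identify a small ball around the given point with its image $O\subset Y$. On a neighborhood of the closure of $O$ we may write $s_j=\iota_{v_j}\Omega$, where $\Omega$ is a holomorphic volume form and $v_1,v_2,v_3$ is a holomorphic frame.

Let $\tau$ be a semipositive $(1,1)$-form, viewed as a Hermitian form on the tangent bundle. Up to positive factors which are independent of $\tau$, the form $\tau\wedge s_j\wedge\bar s_j$ equals $\tau(v_j,v_j)\,\omega^3$ and $\tau^3$ equals $\det(\tau(v_i,v_j))\,\omega^3$. Hadamard's inequality $\det(\tau(v_i,v_j))\leq\prod_j\tau(v_j,v_j)$ hence gives a constant $c_2$, independent of $\tau$, such that
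\begin{align*}
\frac{\tau^3}{\omega^3}\leq c_2\left(\frac{\tau\wedge\Psi}{\omega^3}\right)^2\frac{\tau\wedge\omega^2}{\omega^3}\quad\text{on }O.
\end{align*}

Now take $\tau$ as in (V3), so that the left hand side is $\vol(y)$ almost everywhere. Take cube roots, integrate over $O$ and use H\"older's inequality. Since the singular part of a positive current is positive, we obtain
\begin{align*}
\vol(y)^{1/3}\int_O\omega^3\leq c_2^{1/3}\,(y\cdot[\Psi])^{2/3}\,(y\cdot\omega^2)^{1/3}.
\end{align*}
By Corollary \ref{PositiveRepresentative}, $[\Psi]$ is a positive multiple of $\alpha$.
\end{proof}

\begin{theorem}\label{RankOne}
At every point of $\widetilde Y$, the forms in $\V$ span a space of dimension at most one.
\end{theorem}
\begin{proof}
Otherwise Lemma \ref{UpperVolumeBound} applies to the classes in Proposition \ref{LowerVolumeBound}. It gives $3dt-\varepsilon\leq c_0c_1t^2$ for all rational $0<t\leq1$ and all $0<\varepsilon<3dt$. Letting $\varepsilon\to0$ and then $t\to0$ contradicts $d>0$.
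\end{proof}

\begin{remark}\label{DimensionRemark}
\normalfont
Each of the last three sections depends on the fibers being surfaces. In higher dimensions, the strata in Proposition \ref{BadComponentsContracted} can have negative Euler characteristic. The kernel in Lemma \ref{KernelOfRestriction} need no longer be spanned by divisors. In Proposition \ref{LowerVolumeBound}, higher powers of $E$ appear, and the Hodge index theorem does not control them.
\end{remark}

\section{Isotriviality and rigidity}

In this section we integrate the foliation defined by the forms in $\V$ and deduce Theorems \ref{Isotriviality} -- \ref{Splitting}.

\begin{proposition}\label{CompactLeaves}
Through a general point of $Y$ there passes a subvariety $G$ of positive dimension such that the fundamental group of the normalization of $G$ has finite image in $\Gamma$.
\end{proposition}
\begin{proof}
(a) The subsheaf of $\Omega^2_{\widetilde Y}$ generated by $\V$ is coherent and $\Gamma$-invariant, and by Theorem \ref{RankOne} it has rank one. It therefore descends to a subsheaf $P_0\otimes\mathcal{I}\subset\Omega^2_Y$, where $P_0$ is a line bundle and $\mathcal{I}$ is an ideal sheaf. Choose a birational morphism $\mu\colon Y'\to Y$ from a smooth projective threefold with $\mathcal{I}\cdot\mathcal{O}_{Y'}=\mathcal{O}_{Y'}(-E)$ and set $P=\mu^*P_0(-E)$. The elements of $\V$ then define sections which generate the lift of $P$ to $\widetilde Y'$.

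Fix a Hermitian metric on $P$. Each $s\in\V$ tends to zero at infinity as a $2$-form. Since division by a fixed holomorphic function is continuous with respect to locally uniform convergence, $|s|_P$ also tends to zero at infinity. For the same reason, evaluation at a point of $\widetilde Y'$ is continuous on $\V$. The function
\begin{align*}
\psi(p)=\sup\{|s(p)|_P\ :\ s\in\V,\ \|s\|\leq1\}
\end{align*}
is positive, lower semicontinuous and $\Gamma$-invariant. Thus it has a positive lower bound.

(b) Let $p\in\widetilde Y'$ be a point at which $\mu$ is a local isomorphism and at which not all $2$-forms in $\V$ vanish. Let $\V_p\subset\V$ be the hyperplane of forms which vanish at $p$ and let $s_0$ be a unit vector orthogonal to it. Let $Z_p\subset\widetilde Y'$ be the common zero set of the elements of $\V_p$, viewed as sections of $P$. On $Z_p$ we have $\psi=|s_0|_P$. By (a), the analytic set $Z_p$ is compact.

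(c) Near $p$ write $s_0=\iota_v\Omega$, where $\Omega$ is a holomorphic volume form and $v(p)\neq0$. By Theorem \ref{RankOne}, every $s\in\V_p$ is of the form $s=\varphi s_0$ near $p$, with $\varphi$ holomorphic and $\varphi(p)=0$. Since $s$ and $s_0$ are closed,
\begin{align*}
0=d\varphi\wedge s_0=v(\varphi)\,\Omega.
\end{align*}
Hence $Z_p$ contains the local integral curve of $v$ through $p$. It therefore has a compact irreducible component of positive dimension through $p$. The image $G$ of this component in $Y$ has the required property.
\end{proof}

\textit{Proof of Theorem \ref{Splitting}.} By the work of Koll\'ar \cite[Theorem 4.1]{Kol93} and Campana \cite{Cam94}, there is a rational map $q\colon Y\dashrightarrow Z$ with connected fibers, which is proper over an open set and has the following property. A subvariety through a very general point is contracted by $q$ if and only if the fundamental group of its normalization has finite image under $\rho$. Proposition \ref{CompactLeaves} shows that $\dim Z\leq2$. We may assume that $Z$ is smooth and projective and that $q$ is a morphism on a smooth birational model $\mu\colon Y'\to Y$.

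Let $Z^\circ\subset Z$ be a nonempty Zariski open set over which $q$ is smooth. As $\Gamma$ is torsion free, $\rho$ is trivial on the fibers over $Z^\circ$. Hence it induces a homomorphism $\rho_Z\colon\pi_1(Z^\circ)\to\Gamma$. Every prime divisor in $Z\setminus Z^\circ$ is dominated by a prime divisor of $Y'$. Thus a positive power of its meridian lifts to a loop which is contractible in $Y'$. Using again that $\Gamma$ is torsion free, we conclude that $\rho_Z$ factors through $\pi_1(Z)$.

Since $M$ is aspherical, there is a map $w\colon Z\to M$ such that $w\circ q$ is homotopic to $u\circ\mu$. Let $M'$ be a general fiber of $f\circ\mu$. The restriction of $u\circ\mu$ to $M'$ has degree one. It follows that $\dim Z=2$ and
\begin{align*}
\deg(w)\cdot\deg(q|_{M'})=1.
\end{align*}
In particular, $q|_{M'}$ is birational, and therefore so is $(q,f\circ\mu)\colon Y'\to Z\times C$.

The fibers of $f$ over $B$ have ample canonical bundle, so the general one is isomorphic to the canonical model of $Z$. Hence the map from $B$ to Gieseker's quasi-projective moduli space \cite{Gie77} is constant on a dense set and thus constant. In particular, $Z$ is birational to $M$. $\hfill\Box$\vspace{2mm}

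\textit{Proof of Theorem \ref{Isotriviality}.} If all fibers are isomorphic, then $f$ is a holomorphic fiber bundle by the theorem of Fischer--Grauert \cite{FG65}. Its structure group $\Aut(M)$ is finite, and hence so is the monodromy.

Conversely, suppose that the monodromy is finite. All fibers are aspherical surfaces of general type, and we have to show that the map from $B$ to the moduli space is constant. As any two points of $B$ are joined by a chain of curves, we may assume that $B$ is a smooth affine curve. We are also free to pass to finite covers of $B$. Thus we may assume that the monodromy is trivial and that there is a compactification $Y\to C$ as in Theorem \ref{RetractionExtends}. By Theorem \ref{Splitting}, the general fiber is birational to $M$. Since both surfaces have ample canonical bundle, they are isomorphic. Hence the moduli map is constant. $\hfill\Box$\vspace{2mm}

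\textit{Proof of Theorem \ref{Rigidity}.} Let $H$ be the Hilbert scheme of $5$-canonically embedded smooth surfaces with ample canonical bundle and with the same invariants $K^2$ and $e$ as $M$. It is quasi-projective and defined over $\Q$, see \cite{Gie77}. Let $H_0$ be the connected component which contains $M$. All surfaces in $H_0$ are diffeomorphic to $M$. Since $\Out(\Gamma)$ is finite, Theorem \ref{Isotriviality} applies to the universal family over a resolution of each irreducible component of $H_0$. Hence every surface in $H_0$ is isomorphic to $M$.

Every small deformation of $M$ has ample canonical bundle and occurs in $H_0$, which proves (a). Part (b) follows since $H_0$ contains points with algebraic coordinates.

For (c), note that an aspherical surface $M'$ of general type with fundamental group $\Gamma$ is homotopy equivalent to $M$. Thus $e(M')=e(M)$ and $0<K_{M'}^2\leq3e(M)$. It follows that $M'$ belongs to one of finitely many Hilbert schemes. Each of them has finitely many connected components, and by the above argument the component of $M'$ contains only one isomorphism class. $\hfill\Box$

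\begin{example}\label{PencilExample}
\normalfont
Let $Y\to\mathbb{P}^1$ be the blow-up of an abelian threefold $T$ along the base curve of a Lefschetz pencil of very ample divisors. A smooth fiber $S$ has ample canonical bundle, and its universal cover is a closed submanifold of $\C^3$ and hence Stein. By the Lefschetz theorem, $\pi_1(S)\to\pi_1(Y)$ is an isomorphism. In particular, the outer monodromy is trivial.

However, $Y$ is not uniruled and therefore not birational to $S\times\mathbb{P}^1$. The smooth fibers are not all isomorphic either. Indeed, $S$ has only countably many maps to $T$ up to translation, and only finitely many translates of an ample divisor lie in a given linear system. Thus the conclusions of Theorems \ref{Isotriviality} and \ref{Splitting} fail for this family.
\end{example}

\end{document}
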